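\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Subgroups of 2-knot groups]{Every finitely presented group embeds in a 2-knot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

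\begin{abstract}
I prove that every high dimensional knot group is a virtual retract of the group of a locally flat 2-knot in $S^4$. Consequently there is a 2-knot whose group contains every finitely presented group.
\end{abstract}
\maketitle

\section{Introduction}

By an \emph{$n$-knot} I mean a locally flat $n$-sphere in $S^{n+2}$. Its \emph{group} is the fundamental group of its complement. A group $H$ is a \emph{virtual retract} of a group $\pi$ if it is isomorphic to a retract of a finite index subgroup of $\pi$. In particular, $H$ then embeds in $\pi$.

\begin{thmx}\label{thm}
Let $H$ be a finitely presented group such that $H_1(H;\Z)$ is torsion-free and $H_2(H;\Z)=0$.
\begin{enumerate}
\item There is a 2-knot $K\subseteq S^4$ whose group has $H$ as a virtual retract. One can choose $K$ to bound a locally flat 3-disc in $D^5$ whose exterior is homotopy equivalent to $S^1$.
\item There is a topological integral homology 4-sphere whose fundamental group has $H$ as a virtual retract.
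\end{enumerate}
\end{thmx}

\begin{corx}\label{cor}
For $n\geq 3$, the 2-knot groups and the $n$-knot groups have the same virtual retracts. There is a 2-knot whose group contains every finitely presented group, and there is a homology 4-sphere with the same property. A finitely generated group embeds in a 2-knot group if and only if it is recursively presented.
\end{corx}

So a single 2-knot group contains all finite groups, all knot groups of all dimensions, $\Q$, infinite torsion groups, and Gromov's groups that do not embed coarsely in Hilbert space~\cite{Gr}. A property that passes to subgroups holds for all 2-knot groups only if it holds for all finitely presented groups.

\begin{remark}
Kervaire~\cite{Ke1} showed that for $n\geq 3$ the $n$-knot groups are the finitely presented groups with $H_1\cong\Z$ and $H_2=0$ that are normally generated by one element. He also showed~\cite{Ke2} that every finitely presented group with $H_1=H_2=0$ is the fundamental group of a homology $n$-sphere for $n\geq 5$. Both results fail for 2-knots and homology 4-spheres, because of constraints from duality and from the Euler characteristic; see Hausmann--Weinberger~\cite{HW} and Hillman~\cite[Chapter~14]{Hil}. Thus one cannot ask for $H$ to be the whole group in Theorem~\ref{thm}. The theorem says that Kervaire's results do hold in dimension four up to virtual retracts.

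The closest earlier result is due to Gonz\'alez-Acu\~na--Gordon--Simon~\cite[Section~3]{GGS}. They proved that every finitely presented group embeds in a 3-knot group, and left the case of 2-knots open. They work in the PL category. The knots in this paper are locally flat, and I do not know whether they can be chosen smooth.
\end{remark}

My starting point was the theorem of Powell~\cite{P} that all collections of spanning 3-discs for a trivial 2-link become isotopic in $D^5$. There, a great deal of knotting in $S^4$ disappears in one more dimension, because the exteriors of the pushed-in discs are homotopy equivalent to a wedge of circles. One can ask how complicated the boundary of a 3-disc in $D^5$ can be, given only this condition on its exterior. Theorem~\ref{thm} shows that the condition puts no restriction on the finitely presented subgroups of the knot group.

The difficulty in dimension four is that each relation added to a fundamental group by surgery raises the Euler characteristic by two, while a 2-knot exterior has Euler characteristic zero. However, one relation of the form $\gamma^2=1$, where $\gamma$ is a normal generator, can be imposed at no cost by a satellite construction. I arrange that this one relation implies any prescribed finite list of relations of a certain kind. This uses the symmetries of a finite wreath product, which I first realise without changing the Euler characteristic.

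\begin{remark}
Several ideas in the proof come from earlier work. Amalgams of 2-knot groups over finite cyclic subgroups appear in Gonz\'alez-Acu\~na--Montesinos~\cite{GM} and Kanenobu~\cite{Ka1}. Coprime periods were used to make one relation do the work of many by Kanenobu~\cite{Ka2}, for sums of twist-spun knots; see also~\cite{JKRS}. Lemma~\ref{lem:generate} is in the spirit of Swan~\cite{Sw}. The passage from there to a 4-manifold is a case of the plus construction of Freedman--Quinn~\cite[Section~11.1]{FQ}; compare Adem--Hambleton~\cite{AH}. Although $H$ is arbitrary, the disc embedding theorem is applied only with finite fundamental group.
\end{remark}

\section{Using surgery to realise a finite wreath product}\label{sec:wreath}

Manifolds are topological and embeddings are locally flat. Let
\[J:=SL_2(\F_5)\cong\langle a,b\mid a^3=b^5=(ab)^2\rangle\]
be the fundamental group of the Poincar\'e homology sphere. It is perfect of order $120$, and its only proper nontrivial normal subgroup is its centre $\{1,\varepsilon\}$. The presentation has two generators and two relations, so $H_2(J)=0$. Set $P:=J\times J$.

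Fix an odd integer $\ell>1$. Let $C=\langle\sigma\rangle$ be cyclic of order $\ell$, let $B:=P^{\Z/\ell}$ be the group of functions $\Z/\ell\to P$, and form the wreath product
\[Q:=P\wr C=B\rtimes C,\qquad (\sigma f\sigma^{-1})(x)=f(x-1).\]
So $B$ is a product of $2\ell$ copies of $J$, which $C$ permutes freely. Let $L$ be the lens space $L(\ell,1)$, and identify $\pi_1(L)$ with $C$.

\begin{proposition}\label{prop:block}
There is a compact, connected, oriented cobordism $X$ from $L$ to $L$ with $\chi(X)=0$ and $\pi_1(X)\cong Q$. For a suitable path joining the two ends, both boundary inclusions induce the inclusion $C\leq Q$.
\end{proposition}

Let $F:=C*F_4$, where $F_4$ is free of rank four. Map $F$ onto $Q$ by the identity on $C$ and a surjection from $F_4$ to the copy of $P$ supported at $0\in\Z/\ell$. The kernel $N$ is finitely generated, and it is free by the Kurosh subgroup theorem. Hence $R:=N/[N,N]$ is a $\Z Q$-module that is finitely generated and free over $\Z$. The next two lemmas show that four elements generate this module.

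\begin{lemma}\label{lem:count}
Let $p$ be a prime and let $V$ be a simple $\F_pQ$-module on which $B$ acts nontrivially. Then $\dim\Hom_Q(R,V)\leq 4\dim V$. The inequality is strict if $p$ does not divide $|Q|$.
\end{lemma}

\begin{proof}
Over the algebraic closure $\overline{\F}_p$, the module $V$ becomes a direct sum of Galois conjugate simple modules. So it suffices to prove the statement for a simple $\overline{\F}_pQ$-module $V$ on which $B$ acts nontrivially. Write $h^i(G):=\dim H^i(G;V)$ and $\nu:=1+\sigma+\dots+\sigma^{\ell-1}$.

A crossed homomorphism $F\to V$ is given by arbitrary values on the four free generators and a value in $\ker\nu$ on $\sigma$. The principal ones form a space of dimension $\dim V$, since $V^Q=0$. So $h^1(F)=4\dim V-\dim\nu V$. By the exact sequence
\[0\to H^1(Q;V)\to H^1(F;V)\to\Hom_Q(R,V)\to H^2(Q;V),\]
it is enough to show that
\begin{equation}\label{eqn:ineq}
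h^2(Q)-h^1(Q)\leq\dim\nu V,
\end{equation}
with strict inequality if $p\nmid|Q|$.

By Clifford's theorem, the restriction of $V$ to $B$ is a direct sum of $C$-conjugates of one simple module $W$. This is a tensor product of simple $J$-modules $W_x$, one for each of the $2\ell$ factors. Let $r\geq1$ be the number of nontrivial $W_x$. Each of these has $H^0(J;W_x)=0$.

If $r\geq3$, the K\"unneth theorem gives $H^i(B;V)=0$ for $i\leq2$. Then $h^1(Q)=h^2(Q)=0$ by the Lyndon--Hochschild--Serre spectral sequence, and \eqref{eqn:ineq} holds.

Suppose that $r\leq2$. As $C$ has odd order and permutes the factors freely, no nontrivial element of $C$ preserves the isomorphism class of $W$. So $V$ is induced from $W$. Therefore $\dim\nu V=\dim W$, and $H^i(Q;V)\cong H^i(B;W)$ by Shapiro's lemma. If $r=2$, with nontrivial factors $W_x$ and $W_y$, then
\[H^2(B;W)\cong H^1(J;W_x)\otimes H^1(J;W_y).\]
This has dimension at most $\dim W_x\dim W_y=\dim W$, because $J$ has two generators. If $r=1$, with nontrivial factor $W_x$, then $H^i(B;W)\cong H^i(J;W_x)$ for $i\leq2$, because $J$ is perfect. The presentation complex of $J$ has Euler characteristic one, so $\dim H^2(J;W_x)-\dim H^1(J;W_x)\leq\dim W_x$. This proves \eqref{eqn:ineq}.

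Finally, let $p\nmid|Q|$. The left side of \eqref{eqn:ineq} is zero, so I must show that $\nu V\neq0$. Choose $A\leq J$ of order three. The abelian group $A^{2\ell}\leq B$ is normalised by $C$, and $V$ is a direct sum of weight spaces for it. Since $A$ normally generates the perfect group $J$, it does not act by scalars on a nontrivial $W_x$. So $V$ has two weights $\omega,\omega'\in(\Z/3)^{2\ell}$ that differ in exactly one coordinate, say $x$.

Suppose they were fixed by nontrivial elements $\rho,\rho'\in C$ respectively. Then $(1-\rho)(1-\rho')$ would annihilate $\omega-\omega'$. But the coordinate of $(1-\rho)(1-\rho')(\omega-\omega')$ at $\rho x$ is $-1$ or $-2$ times a nonzero element of $\Z/3$. So some weight has trivial stabiliser in $C$. The translates of a nonzero vector $v$ of that weight lie in distinct weight spaces, whence $\nu v\neq0$.
\end{proof}

\begin{lemma}\label{lem:generate}
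There is a surjection of $\Z Q$-modules $(\Z Q)^4\to R$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the kernel of $\Z Q\to\Z C$, and let $\wt B\leq F$ be the preimage of $B$. There is an exact sequence of $\Z C$-modules
\[H_2(B)\to R/\mathfrak aR\to H_1(\wt B)\to H_1(B),\]
whose outer terms vanish. The group $\wt B$ is free on the $C$-conjugates of the four generators of $F_4$. So $R/\mathfrak aR\cong(\Z C)^4$.

Let $V_1,\dots,V_k$ be the simple $\Z Q$-modules on which $B$ acts nontrivially and whose characteristic divides $|Q|$. Let $\mathfrak m_i$ be the annihilator of $V_i$. The module $R/\mathfrak m_iR$ is a sum of copies of $V_i$, and by Lemma~\ref{lem:count} it is a quotient of $(\Z Q/\mathfrak m_i)^4$. The ideals $\mathfrak a,\mathfrak m_1,\dots,\mathfrak m_k$ are pairwise comaximal. By the Chinese remainder theorem there is a map $\psi\colon(\Z Q)^4\to R$ that is onto modulo each of them. It has the following property.
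\begin{itemize}
\item[$(*)$] Every simple quotient of $\coker\psi$ has characteristic prime to $|Q|$ and a nontrivial action of $B$.
\end{itemize}
Property $(*)$ implies that $\coker\psi$ is finite, of order prime to $|Q|$. Among the maps satisfying $(*)$, choose one with the smallest cokernel. Suppose for a contradiction that this cokernel has a simple quotient $V$, of characteristic $p$.

The lattices $\im\psi$ and $R$ span the same $\Q Q$-module, and $p\nmid|Q|$, so their reductions modulo $p$ are isomorphic. Lemma~\ref{lem:count} gives $\dim\Hom_Q(\im\psi,V)<4\dim V$. Thus some map $(\Z Q)^4\to V$ is nonzero on $U:=\ker\psi$. Lift it along $R\to\coker\psi\to V$ to a map $\beta\colon(\Z Q)^4\to R$. Then $\beta(U)\not\subseteq\im\psi$.

Since $R$ is torsion-free, $U$ is a direct summand of $(\Z Q)^4$ as an abelian group. Summing the $Q$-conjugates of a projection gives a $\Z Q$-linear map $\kappa\colon(\Z Q)^4\to U$ that is multiplication by $|Q|$ on $U$. Set
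\[\psi':=\psi+|Q|\,\beta\kappa.\]
This agrees with $\psi$ modulo $|Q|R$, so $\coker\psi'$ is also finite of order prime to $|Q|$. As $\psi'(U)=|Q|^2\beta(U)$, it follows that $\beta(U)\subseteq\im\psi'$. Then $\im\psi\subseteq\im\psi'$ as well. So $\coker\psi'$ is a proper quotient of $\coker\psi$. In particular $\psi'$ satisfies $(*)$, which contradicts the choice of $\psi$.
\end{proof}

I will use the sphere embedding theorem in the following form; see~\cite[Chapter~5]{FQ} and~\cite{PRT}. Let $b_1,\dots,b_k$ be disjointly embedded framed 2-spheres in the interior of a connected 4-manifold with finite fundamental group. Suppose there are framed immersed 2-spheres $a_1,\dots,a_k$ with equivariant intersection numbers $\lambda(a_i,b_j)=\delta_{ij}$. Then the $b_j$ are regularly homotopic to disjointly embedded framed spheres that have a collection of geometrically dual immersed spheres.

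\begin{proof}[Proof of Proposition~\ref{prop:block}]
The spin manifold $X_1:=(L\times[0,1])\#\,4(S^1\times S^3)$ has fundamental group $F$ and Euler characteristic $-8$. By Lemma~\ref{lem:generate}, choose $r_1,\dots,r_4\in N$ whose classes generate the module $R$. Each element of $N$ is a product of conjugates of the $r_i^{\pm1}$ and an element of $[N,N]$. So there are $c_1,\dots,c_k\in[N,N]$ that, with the $r_i$, normally generate $N$ in $F$. Perform surgery on disjoint circles representing the $r_i$ and the $c_j$, framed so that the result $X_2$ is spin. Then $\pi_1(X_2)\cong Q$ and $\chi(X_2)=2k$.

Let $b_j:=\{0\}\times S^2$ be the belt sphere in the copy of $D^2\times S^2$ added for $c_j$. The exterior of the surgery circles in $X_1$ has fundamental group $F$. In its cover with fundamental group $N$, a push-off of $c_j$ lifts to a null-homologous loop. Cap off a null-homology with a lift of $D^2\times\{\mathrm{pt}\}$. This gives a class $a_j\in H_2(\wt X_2)\cong\pi_2(X_2)$, and with suitable choices of lifts and orientations $\lambda(a_i,b_j)=\delta_{ij}$. Since $X_2$ is spin, each $a_j$ is represented by a framed immersion.

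Apply the sphere embedding theorem, and let $X$ be the result of surgery on the $k$ spheres it produces. Then $\chi(X)=0$. The geometric duals show that the meridians of these spheres are null-homotopic in their exterior. So the inclusions of that exterior into $X_2$ and into $X$ both induce isomorphisms on fundamental groups. Hence $\pi_1(X)\cong Q$, and the statement about the boundary is inherited from $L\times[0,1]$.
\end{proof}

\section{Using one relation to impose many}\label{sec:relation}

Let $P_1,\dots,P_n$ be copies of $P$, and let $G:=P_1*\dots*P_n*\langle s\rangle$, where $s$ has infinite order. An \emph{elementary relation} is specified by a triple $(A,\theta,u)$. Here $A$ is a perfect subgroup of some $P_k$, $\theta$ is an automorphism of $A$ with $\theta^2=\Id$, and $u\in G$. The relation is
\[(usu^{-1})\,a\,(usu^{-1})^{-1}=\theta(a)\quad\text{for all }a\in A.\]
Fix elementary relations $(A_j,\theta_j,u_j)$ for $j=1,\dots,m$, with $m\geq1$ and $A_j\leq P_{k_j}$. Let $\Gamma$ be the quotient of $G$ by these relations and $s^2=1$.

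Choose distinct primes $p_1,\dots,p_m>5^{3|P|+1}$, and take $\ell:=p_1\cdots p_m$ in Section~\ref{sec:wreath}. Put $Q_k:=P_k\wr C$ and
\[\Lambda:=\big\langle\, Q_1*_C\cdots*_CQ_n,\ s\ \big|\ s\sigma s^{-1}=\sigma^{-1}\big\rangle.\]
Including each $P_k$ in $Q_k$ as the constant functions defines a homomorphism $G\to\Lambda$.

Let $D$ be the dihedral group of permutations $x\mapsto\pm x+c$ of $\Z/\ell$, and let $\delta\in D$ be $x\mapsto-x$. There is a homomorphism
\[\Phi\colon\Lambda\to\Gamma^{\Z/\ell}\rtimes D,\]
which on $Q_k$ is induced by $P_k\to\Gamma$, and which sends $s$ to the product of the constant function $s$ with $\delta$.

\begin{proposition}\label{prop:relation}
There is an element $\gamma\in\Lambda$ such that $\Omega:=\Lambda/\nc{\gamma^2}$ has the following properties.
\begin{enumerate}
\item The elements $\gamma$ and $s$ are conjugate in $\Omega$, and $\gamma$ normally generates $\Omega$.
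\item The homomorphism $G\to\Omega$ factors through $\Gamma$.
\item The homomorphism $\Phi$ factors through $\Omega$.
\end{enumerate}
\end{proposition}

Two lemmas prepare for the proof. In both, $A\leq P$ is perfect, $\theta$ is an automorphism of $A$ with $\theta^2=\Id$, and $p>5^{3|P|+1}$. Let $Y:=A^{\Z/p}$. For $f\in Y$ write $f_i(x):=f(x-i)$, and form $Y\rtimes\langle\rho\rangle$, where $\rho$ has order $p$ and $\rho f\rho^{-1}=f_1$. Define an automorphism $\iota$ of $Y$ by $\iota(f)(x):=\theta(f(-x))$. Then $\iota^2=\Id$ and $\iota(f_i)=\iota(f)_{-i}$.

\begin{lemma}\label{lem:differences}
There is an element $c\in Y$ such that, with $d:=\iota(c)^{-1}c$, the elements $d_id_j^{-1}$, for $i,j\in\Z/p$, generate $Y$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_k$ list every element of $A$ three times, so that $k=3|A|$. Define $c(5^i):=a_i$ for $1\leq i\leq k$, and let $c$ be trivial elsewhere. Then $d(5^i)=a_i$, and $d$ is trivial outside $\Pi:=\{\pm5^i\mid1\leq i\leq k\}$. Let $Y'$ be the subgroup generated by the $d_id_j^{-1}$. It is normalised by $\rho$.

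Fix a nonzero $y\in\Z/p$. I claim that $5^i+y\in\Pi$ for at most two values of $i$. Indeed, such an $i$ gives a congruence $y\equiv\pm5^j-5^i$. As $p>4\cdot5^k$, the integer on the right is determined by $y$. This integer has a unique expansion in base five with digits in $\{-2,\dots,2\}$. The expansion has at most two nonzero digits, and one of them is in position $i$. This proves the claim.

So for each $a\in A$ there is an $i$ with $a_i=a$ and $5^i+y\notin\Pi$. Choose also $x\in\Z/p$ with $x,x+y\notin\Pi$. Then $d_{-5^i}d_{-x}^{-1}$ has value $a$ at $0$ and value $1$ at $y$. In other words, evaluation at $0$ maps $Y'_y:=\{f\in Y'\mid f(y)=1\}$ onto $A$.

The iterated commutator subgroup $[Y'_1,[Y'_2,\dots,[Y'_{p-2},Y'_{p-1}]\cdots]]$ is supported at $0$. It still maps onto $A$, since $A$ is perfect. Thus $Y'$ contains one factor of $Y$, and hence all of them.
\end{proof}

\begin{lemma}\label{lem:split}
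Let $c$ and $d$ be as in Lemma~\ref{lem:differences}. Suppose that $Y\rtimes\langle\rho\rangle$ maps to some group, in which there is an element $g$ with $g\rho g^{-1}=\rho^{-1}$. Then in that group $(gd)^2=1$ if and only if
\[g^2=1\quad\text{and}\quad gfg^{-1}=\iota(f)\text{ for all }f\in Y.\]
In this case $gd=c^{-1}gc$.
\end{lemma}

\begin{proof}
Note that $\iota(d_i)=d_{-i}^{-1}$. If $(gd)^2=1$ then $gdg^{-1}=d^{-1}g^{-2}$. Conjugate this by $\rho^{-i}$. Since $g$ inverts $\rho$ and $g^2$ commutes with $\rho$, the result is $gd_ig^{-1}=d_{-i}^{-1}g^{-2}$. Therefore
\[g\,d_id_j^{-1}g^{-1}=d_{-i}^{-1}d_{-j}=\iota(d_id_j^{-1}).\]
By Lemma~\ref{lem:differences}, $gfg^{-1}=\iota(f)$ for all $f\in Y$. In particular $gdg^{-1}=d^{-1}$, so $g^2=1$.

Conversely, the displayed conditions in the statement give $c^{-1}gc=g\,\iota(c)^{-1}c=gd$, and so $(gd)^2=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
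Let $Y_j\leq Q_{k_j}$ consist of the functions $\Z/\ell\to A_j$ that factor through $\Z/p_j$. Let $\rho_j\in C$ be translation by the residue that is $1$ modulo $p_j$ and $0$ modulo the other $p_i$. Then $Y_j\rtimes\langle\rho_j\rangle$ is a group of the kind just considered. Write $\iota_j$, $c^{(j)}$ and $d^{(j)}$ for the automorphism and elements associated with $\theta_j$. In $\Lambda$, the element $\rho_j$ commutes with every $P_k$ and with $Y_i$ for $i\neq j$, and it is inverted by $s$.

Starting from $\gamma_0:=s$ and $v_0:=1$, define elements of $\Lambda$ by
\[w_j:=u_jv_{j-1},\qquad \gamma_j:=\gamma_{j-1}\,w_j^{-1}d^{(j)}w_j,\qquad v_j:=u_j^{-1}c^{(j)}w_j.\]
Consider the system of relations
\[\mathcal R_j:\qquad s^2=1,\qquad (u_isu_i^{-1})\,f\,(u_isu_i^{-1})^{-1}=\iota_i(f)\quad\text{for }i\leq j\text{ and }f\in Y_i.\]
I claim that in any quotient of $\Lambda$, the relation $\gamma_j^2=1$ holds if and only if $\mathcal R_j$ holds, and that then $\gamma_j=v_j^{-1}sv_j$.

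This is clear for $j=0$. For $j\geq1$ let $g:=w_j\gamma_{j-1}w_j^{-1}$. This is a word in $s$, the $P_k$ and $Y_1,\dots,Y_{j-1}$, with exponent sum one in $s$. So $g$ inverts $\rho_j$. Also $w_j\gamma_jw_j^{-1}=gd^{(j)}$. By Lemma~\ref{lem:split}, $\gamma_j^2=1$ if and only if $\gamma_{j-1}^2=1$ and $g$ acts on $Y_j$ by $\iota_j$. By induction $\gamma_{j-1}^2=1$ is equivalent to $\mathcal R_{j-1}$, and it implies that $g=u_jsu_j^{-1}$. This proves the equivalence. When the relations hold, Lemma~\ref{lem:split} also gives
\[\gamma_j=w_j^{-1}(c^{(j)})^{-1}u_jsu_j^{-1}c^{(j)}w_j=v_j^{-1}sv_j,\]
which completes the induction.

Take $\gamma:=\gamma_m$, so that $\Omega$ is the quotient of $\Lambda$ by $\mathcal R_m$. In $\Omega$, killing $\gamma$ kills its conjugate $s$. Then $\sigma=\sigma^{-1}$, so $\sigma=1$ as $\ell$ is odd. The quotient $Q_k/\nc{\sigma}$ is the abelianisation of $P$, which is trivial. This proves~(1).

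On the constant functions $A_j\leq Y_j$, the automorphism $\iota_j$ is $\theta_j$. So $\mathcal R_m$ includes the defining relations of $\Gamma$, which proves~(2).

Constant functions commute with $D$. Hence $\Phi(s)^2=1$, and $\Phi(u_jsu_j^{-1})$ is the product of the constant function $u_jsu_j^{-1}$ with $\delta$. By the elementary relations in $\Gamma$, this conjugates $\Phi(f)$ to $\Phi(\iota_j(f))$ for $f\in Y_j$. So $\Phi$ respects $\mathcal R_m$, which proves~(3).
\end{proof}

\section{Encoding a group by elementary relations}\label{sec:encode}

Let $H$ be as in Theorem~\ref{thm}. For a finite set $T$, write $H\wr\Sym(T):=H^T\rtimes\Sym(T)$.

\begin{proposition}\label{prop:encode}
There are a group $\Gamma$ as in Section~\ref{sec:relation}, a finite set $T$ with $|T|$ divisible by $120$, and homomorphisms
\[H\xrightarrow{\ \alpha\ }\Gamma\xrightarrow{\ \varphi\ }H\wr\Sym(T)\]
with the following properties.
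\begin{enumerate}
\item The element $\varphi(s)$ is a fixed point free involution in $\Sym(T)$.
\item The subgroup $\alpha(H)$ lies in the normal closure of $P_1$.
\item The composite $\varphi\alpha$ takes values in $H^T$, and one of its coordinates is $\Id_H$.
\end{enumerate}
\end{proposition}

Let $E(T)\leq H\wr\Sym(T)$ be the subgroup of elements $(h_x)_{x\in T}\,\eta$ such that the permutation $\eta$ is even and $\sum_x[h_x]=0$ in $H_1(H)$.

\begin{lemma}\label{lem:normal}
If $|T|\geq5$, then every nontrivial element of $\Alt(T)$ normally generates $E(T)$.
\end{lemma}

\begin{proof}
The normal closure contains the simple group $\Alt(T)$. For $h\in H$, let $h_{xy}\in E(T)$ be the tuple with $h$ at $x$, with $h^{-1}$ at $y$, and with $1$ elsewhere. Given distinct $x,y,z\in T$, choose $\eta\in\Alt(T)$ with $\eta(x)=y$ and $\eta(z)=z$. Then $h_{xy}=h_{xz}\,\eta\,h_{xz}^{-1}\eta^{-1}$ lies in the normal closure. Multiplying by such elements reduces any tuple in $E(T)$ to one supported at $x$, with value in $[H,H]$. These lie in the normal closure too, since $[h_{xy},h'_{xz}]$ is supported at $x$ with value $[h,h']$.
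\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:encode}]
Choose $\mu_1,\dots,\mu_r\in H$ representing a basis of $H_1(H)$, and write $[h]=\sum_ie_i(h)[\mu_i]$. Let $T_0$ be a finite free $J$-set with $|T_0|>r$. Define an injective homomorphism
\[\beta\colon H\to E(T_0),\qquad h\mapsto\big(h,\mu_1^{-e_1(h)},\dots,\mu_r^{-e_r(h)},1,\dots,1\big).\]
Let $T_1$ be a second copy of $T_0$, let $T:=T_0\sqcup T_1$, and let $\tau\in\Alt(T)$ exchange the two copies. For $i=0,1$, the action on $T_i$ gives a subgroup $J_i\leq\Alt(T_i)$, with central involution $\varepsilon_i$. Inside $E(T)$, the group $J_1$ commutes with $E(T_0)$. Conjugation by $\tau$ is the automorphism $\theta$ of $J_0\times J_1$ that exchanges the factors.

By Lemma~\ref{lem:normal}, $E(T_0)$ is generated by conjugates of $J_0$, and also by conjugates of $\varepsilon_0$. As $H$ is finitely generated, there are $g_1,\dots,g_q\in E(T_0)$ such that $\beta(H)$ lies in the normal closure of $J_0$ in the group generated by $J_0$ and the $g_i\varepsilon_0g_i^{-1}$. Since $\varepsilon_1$ commutes with $E(T_0)$, this remains true when $g_i\varepsilon_0g_i^{-1}$ is replaced by
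\[t_i:=g_i\varepsilon_0\varepsilon_1g_i^{-1}.\]
Each $t_i$ commutes with $J_1$. The permutations $\varepsilon_0\varepsilon_1$ and $\tau$ are both fixed point free involutions, and $\tau$ commutes with a transposition, so they are conjugate in $\Alt(T)$. Hence $t_i=\bar u_i\tau\bar u_i^{-1}$ for some $\bar u_i\in E(T)$.

Now define $\varphi\colon G\to E(T)$. Send $s$ to $\tau$, identify $P_1$ with $J_0\times J_1$, and map $P_2,\dots,P_n$ onto conjugates of $J_0\times J_1$. By Lemma~\ref{lem:normal}, I can choose $n$ and these conjugates so that each $\bar u_i$ has a preimage $u_i\in G$.

Let $G_0\leq G$ be generated by $J_0$ and the elements $u_isu_i^{-1}$. Take a finite presentation of $H$, with generators $h_1,\dots,h_k$. By the choice of the $t_i$, there are finitely many $f_b\in G_0$, and elements $\wt h_1,\dots,\wt h_k$ of the group generated by the subgroups $f_bJ_0f_b^{-1}$, such that $\varphi(\wt h_i)=\beta(h_i)$. Substituting the $\wt h_i$ into the relators of $H$ gives finitely many elements $\wt r_a\in G_0\cap\ker\varphi$. Define $\Gamma$ using the elementary relations
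\[(J_1,\Id,u_i)\ \text{ for all }i,\qquad(P_1,\theta,1),\qquad(P_1,\theta,f_b^{-1}\wt r_af_b)\ \text{ for all }a,b.\]
All of these hold in $E(T)$, as does $s^2=1$. So $\varphi$ factors through $\Gamma$.

In $\Gamma$, the first family of relations shows that $G_0$ commutes with $J_1$. Let $w:=f_b^{-1}\wt r_af_b\in G_0$ and let $x\in J_1$. The remaining relations give
\[\theta(x)=(wsw^{-1})\,x\,(wsw^{-1})^{-1}=w\,sxs^{-1}w^{-1}=w\,\theta(x)\,w^{-1}.\]
So $w$ commutes with $J_0$. Equivalently, $\wt r_a$ commutes with $f_bJ_0f_b^{-1}$. This holds for all $a$ and $b$, so every $\wt r_a$ is central in $\wt H:=\langle\wt h_1,\dots,\wt h_k\rangle\leq\Gamma$.

The kernel of $\beta^{-1}\varphi\colon\wt H\to H$ is normally generated by the $\wt r_a$. So $\wt H$ is a central extension of $H$. Since $H_1(H)$ is free abelian and $H_2(H)=0$, the group $H^2(H;Z)$ vanishes for every trivial module $Z$. The extension therefore has a splitting $\alpha\colon H\to\wt H$. It satisfies $\varphi\alpha=\beta$, and properties (1)--(3) follow.
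\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:proof}

Take $\Gamma$, $T$, $\alpha$ and $\varphi$ from Proposition~\ref{prop:encode}. Then take $\ell$, $\Lambda$, $\gamma$ and $\Omega$ from Section~\ref{sec:relation}, and $X$ from Proposition~\ref{prop:block}.

Complex conjugation on $S^3\subseteq\mathbb C^2$ induces an orientation-preserving diffeomorphism of $L$ that inverts $\pi_1(L)$. Glue $n$ copies of $X$ end to end in a cycle, using this diffeomorphism once and the identity otherwise. The result is a closed oriented 4-manifold $M_0$ with $\pi_1(M_0)\cong\Lambda$ and $\chi(M_0)=0$.

Let $\Sigma$ be the Poincar\'e homology sphere, and write $\pi_1(\Sigma\times S^1)=J\times\langle z\rangle$. Let $M$ be obtained from $M_0\#(\Sigma\times S^1)$ by surgery on a circle representing $\gamma\varepsilon^{-1}$. Then $\chi(M)=0$. Since $\varepsilon^2=1$, its fundamental group is
\[\pi:=\pi_1(M)\cong\big(\Omega*(J\times\langle z\rangle)\big)/\nc{\gamma\varepsilon^{-1}}.\]
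By Proposition~\ref{prop:relation}(1), killing $J$ kills $\Omega$ and leaves $\langle z\rangle\cong\Z$. The normal closure of $J$ is perfect. So it is the commutator subgroup of $\pi$, and $H_1(M)\cong\Z$ is generated by $z$.

Choose a noncentral element $a\in J$ and set $\mu:=az$. Killing $\mu$ makes $a$ commute with $J$. This kills $J$, because $J/\langle\varepsilon\rangle\cong A_5$ has trivial centre, and then it kills $z$. So $\mu$ normally generates $\pi$. Surgery on a circle representing $\mu$ gives a closed simply-connected 4-manifold with Euler characteristic two. By Freedman~\cite{Fr} this is homeomorphic to $S^4$. Let $K\subseteq S^4$ be the belt sphere of the surgery. Its exterior is the exterior of a circle in $M$, so the group of $K$ is $\pi$.

Surgery on a circle representing $z$ instead gives a closed oriented 4-manifold $M'$ with $H_1(M')=0$ and $\chi(M')=2$. Thus $M'$ is a homology 4-sphere, and $\pi_1(M')\cong\pi/\nc z$.

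Next I construct the virtual retractions. Put $T':=T\times\Z/\ell$. The maps $\Phi$ and $\varphi$ give a homomorphism
\[\Psi\colon\Omega\to\Gamma^{\Z/\ell}\rtimes D\to(H\wr\Sym(T))^{\Z/\ell}\rtimes D\leq H\wr\Sym(T').\]
It sends $s$ to the permutation $\varphi(s)\times\delta$ of $T'$, which is a fixed point free involution. As $|T'|$ is divisible by $120$, the group $J$ acts freely on $T'$, and $\varepsilon$ then also acts as a fixed point free involution. Any two such involutions are conjugate, and $\gamma$ is conjugate to $s$ in $\Omega$. So after conjugating this action, I obtain a homomorphism $J\to H\wr\Sym(T')$ that sends $\varepsilon$ to $\Psi(\gamma)$. Sending $z$ to $1$, this extends $\Psi$ to $\pi$, and the extension factors through $\pi_1(M')$.

Let $j\colon H\to\Gamma\to\Omega\to\pi$ be the composite given by $\alpha$ and Proposition~\ref{prop:relation}(2). By Proposition~\ref{prop:encode}(2), $\Phi$ sends the image of $h\in H$ to the constant function $\alpha(h)$. By Proposition~\ref{prop:encode}(3), $\Psi j$ takes values in $H^{T'}$, and its coordinate at some $x\in T'$ is $\Id_H$. The group $\pi$ acts on the finite set $T'$ through $\Psi$. The stabiliser $\pi_x$ of $x$ has finite index and contains $j(H)$. On $\pi_x$, the $x$ coordinate of $\Psi$ is a homomorphism $\pi_x\to H$, and it is a left inverse to $j$. So $H$ is a virtual retract of $\pi$. The same argument applies to $\pi_1(M')$.

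It remains to find the 3-disc. This is a standard application of surgery theory, which uses only that $[\pi,\pi]$ is perfect. The manifold $M$ has the homology of $S^1\times S^3$. Maps to $S^1$ and $S^3$ representing generators of $H^1(M)$ and $H^3(M)$ give a degree one map $f\colon M\to S^1\times S^3$. With coefficients in $\Z[\Z]$, its first homology kernel is the abelianisation of $[\pi,\pi]$, which is zero. By duality, only the second homology kernel can be nonzero, and it is stably free of rank $\chi(M)=0$. So $f$ is a $\Z[\Z]$-homology equivalence.

Since $M$ is spin with signature zero, its Kirby--Siebenmann invariant vanishes and its stable normal bundle is trivial. So $f$ underlies a normal map. Topological normal invariants of $S^1\times S^3$ are detected by the signature, so this map is normally bordant to the identity. Capping off the bordism gives a degree one normal map $(W,M)\to(S^1\times D^4,S^1\times S^3)$. As its boundary is a $\Z[\Z]$-homology equivalence, it has a surgery obstruction in $L_5(\Z[\Z])$; see~\cite{W,CS}. By Shaneson~\cite{Sh}, this group is infinite cyclic, generated by the obstruction of the closed normal map $S^1\times E_8\to S^1\times S^4$. Taking sums along circles with copies of this map or its negative removes the obstruction. After surgery in the interior, $W$ is homotopy equivalent to $S^1$.

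Attach a 2-handle to $W$ along the framed circle used to construct $K$. The result is contractible with boundary $S^4$, so it is homeomorphic to $D^5$. The cocore of the handle is a 3-disc with boundary $K$ and exterior $W$. This completes the proof of Theorem~\ref{thm}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
A 2-knot group satisfies Kervaire's conditions, so it is an $n$-knot group for $n\geq3$. Conversely, every $n$-knot group satisfies the hypotheses of Theorem~\ref{thm}. The first statement follows, since a virtual retract of a virtual retract is a virtual retract.

Higman~\cite{Hig} proved that a finitely generated group embeds in a finitely presented group if and only if it is recursively presented. He also proved that there is a finitely presented group containing every finitely presented group. By~\cite[Section~3]{GGS}, that group embeds in a 3-knot group $H$. Applying Theorem~\ref{thm} to $H$ gives the second statement. The third follows from the second and Higman's theorem, because 2-knot groups are finitely presented.
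\end{proof}

\begin{remark}
The construction of $M$ leaves the smooth category only at the sphere embedding theorem. If the subgroup $N\leq C*F_4$ of Section~\ref{sec:wreath} were normally generated by four elements, that step would be unnecessary, and $K$ would be a smooth 2-knot in a smooth homotopy 4-sphere. Lemma~\ref{lem:generate} shows that the module $N/[N,N]$ gives no obstruction to this. I do not know whether it is true.
\end{remark}

\begin{thebibliography}{JKRS}

\bibitem[AH]{AH} A.~Adem and I.~Hambleton, \emph{Minimal Euler characteristics for even-dimensional manifolds with finite fundamental group}, Forum Math. Sigma \textbf{11} (2023).

\bibitem[CS]{CS} S.~E.~Cappell and J.~L.~Shaneson, \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. \textbf{99} (1974), 277--348.

\bibitem[Fr]{Fr} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

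\bibitem[FQ]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GGS]{GGS} F.~Gonz\'alez-Acu\~na, C.~McA.~Gordon, and J.~Simon, \emph{Unsolvable problems about higher-dimensional knots and related groups}, Enseign. Math. \textbf{56} (2010), 143--171.

\bibitem[GM]{GM} F.~Gonz\'alez-Acu\~na and J.~M.~Montesinos, \emph{Ends of knot groups}, Ann. of Math. \textbf{108} (1978), 91--96.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem[HW]{HW} J.-C.~Hausmann and S.~Weinberger, \emph{Caract\'eristiques d'Euler et groupes fondamentaux des vari\'et\'es de dimension 4}, Comment. Math. Helv. \textbf{60} (1985), 139--144.

\bibitem[Hig]{Hig} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem[Hil]{Hil} J.~A.~Hillman, \emph{Four-manifolds, geometries and knots}, Geom. Topol. Monogr. \textbf{5}, 2002.

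\bibitem[JKRS]{JKRS} J.~M.~Joseph, M.~R.~Klug, B.~M.~Ruppik, and H.~R.~Schwartz, \emph{Unknotting numbers of 2-spheres in the 4-sphere}, J. Topol. \textbf{14} (2021), 1321--1350.

\bibitem[Ka1]{Ka1} T.~Kanenobu, \emph{Groups of higher-dimensional satellite knots}, J. Pure Appl. Algebra \textbf{28} (1983), 179--188.

\bibitem[Ka2]{Ka2} T.~Kanenobu, \emph{Weak unknotting number of a composite 2-knot}, J. Knot Theory Ramifications \textbf{5} (1996), 161--166.

\bibitem[Ke1]{Ke1} M.~A.~Kervaire, \emph{Les n\oe uds de dimensions sup\'erieures}, Bull. Soc. Math. France \textbf{93} (1965), 225--271.

\bibitem[Ke2]{Ke2} M.~A.~Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. \textbf{144} (1969), 67--72.

\bibitem[P]{P} M.~Powell, \emph{Spanning 3-discs in the 4-sphere pushed into the 5-disc}, arXiv preprint, December 2025.

\bibitem[PRT]{PRT} M.~Powell, A.~Ray, and P.~Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, Selecta Math. \textbf{31} (2025).

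\bibitem[Sh]{Sh} J.~L.~Shaneson, \emph{Wall's surgery obstruction groups for $G\times\Z$}, Ann. of Math. \textbf{90} (1969), 296--334.

\bibitem[Sw]{Sw} R.~G.~Swan, \emph{Minimal resolutions for finite groups}, Topology \textbf{4} (1965), 193--208.

\bibitem[W]{W} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, second edition, American Mathematical Society, 1999.

\end{thebibliography}
\end{document}
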